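# The topological Hedetniemi conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** The topological Hedetniemi conjecture states that ind(X×Y) = min(ind X, ind Y) for finite free ℤ/2-complexes. We construct complexes of index at least 14 whose product has index at most 12. More generally, for every nontrivial finite group we construct two complexes of index M whose product has index O(log M). This also answers Csorba's question on the index of a join.

## 1. Introduction

Let G be a nontrivial finite group, and let E_dG be the join of d+1 copies of G. The *index* ind X of a free G-space X is the least d for which there is an equivariant map X → E_dG. For G = ℤ/2, the space E_dG is the antipodal sphere S^d. Products carry the diagonal action.

Matsushita [14] and Wrochna [21] showed that Hedetniemi's conjecture on colouring graph products implies the following statement, which Wrochna conjectured.

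**Topological Hedetniemi conjecture.** For all finite free ℤ/2-complexes X and Y, we have ind(X×Y) = min(ind X, ind Y).

Equivalently, every sphere S^d is *multiplicative*: if X×Y maps equivariantly to S^d, then so does X or Y.

### Previous results

Shitov [17] disproved Hedetniemi's conjecture. Raanes [15] then constructed graphs of arbitrarily large chromatic number with a 4-colourable product. Neither result decides the topological conjecture, about which the following was known (see also the survey [22]).

- The spheres S^0 and S^1 are multiplicative [14, 21].
- The analogous identity holds for the coindex (Simonyi and Zsbán [18]).
- It also holds for the homological index, and the conjecture itself holds when one factor is a sphere (Daneshpajouh, Karasev and Volovikov [7]).
- The analogue for G fails if G is neither cyclic of prime-power order nor generalised quaternion (Bui and Daneshpajouh [3]).

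Daneshpajouh [6] defined the *topological Poljak–Rödl function*

$$T_G(M)=\min\{\operatorname{ind}(X\times Y):\ \operatorname{ind}X=\operatorname{ind}Y=M\},$$

where X and Y range over finite free G-complexes. He proved that T_G = 0 for the groups in the last item. His paper, from August 2026, lists the ℤ/2 conjecture as open. To my knowledge, no bound better than the trivial T_G(M) ≤ M was known for any of the remaining groups.

### New results

**Theorem 1.** For every d ≥ 12 there are finite free ℤ/2-complexes X and Y with

$$\operatorname{ind}(X\times Y)\le d<\min(\operatorname{ind}X,\operatorname{ind}Y).$$

**Theorem 2.** Let G be a finite group and p a prime dividing |G|. For every M ≥ 2,

$$T_G(M)\le(4p-3)\lceil\log_2(M+1)\rceil+4 .$$

Thus the conjecture fails exponentially, and it fails for every nontrivial finite group.

The join always satisfies ind(X∗Y) ≤ ind X + ind Y + 1. Csorba found ℤ/2-spaces for which the two sides differ by 1 [5], and asked whether the difference can be arbitrarily large [4, §3.7]. This remained open for cyclic groups of prime-power order and generalised quaternion groups [6, Question 2]. The answer is yes.

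**Corollary 3.** For every nontrivial finite group G and every M ≥ 2, there are finite free G-complexes X and Y of index M with ind(X∗Y) ≤ M + O(log M).

Since ind(X∗Y) ≥ M, this is asymptotically optimal.

For a graph H, the topological lower bound on the chromatic number is χ(H) ≥ ind Hom(K₂,H) + 2. Hedetniemi's conjecture fails exponentially even when both chromatic numbers are replaced by this bound.

**Corollary 4.** For every M ≥ 2 there are finite graphs H₁ and H₂ with ind Hom(K₂,H_i) ≥ M for i = 1, 2, and χ(H₁×H₂) ≤ 5⌈log₂(M+1)⌉ + 6.

### The idea

The construction resembles the link graphs of Jia and Wood [10]. They make the walks ("links") of a graph the vertices of a new graph, with two walks adjacent when one slides ("shunts") to the other. Shunting keeps the new graph topologically large, in the sense of clique minors. Yet restricting a walk to its middle maps each link graph to an earlier one, and this recursion gives colourings with few colours.

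We work with closed walks in spheres. A closed walk has no middle, so it can be evaluated only after a position on it has been marked.

Our space X is a recursive tower of closed walks. Their parameter circles twist over the base, so positions cannot be marked continuously. Our lower bound for ind X roughly doubles with each level of the tower. The space Y supplies the marks. At each level it fails to do so only on a set of index 0, so our upper bound for ind(X×Y) grows by just 1 per level.

As in [15], the two factors are large for different reasons. For X the reason is K-theory, in the tradition of Stolz [19]. For Y it is the mod p cohomology of configuration spaces.

## 2. Preliminaries

All spaces are metrizable. We use three standard facts; see [13, §6.2] for background.

**(I1)** A free G-complex of dimension at most d maps equivariantly to every (d−1)-connected G-space.

**(I2)** If invariant open sets U₁, …, U_r cover Z, then ind Z + 1 ≤ Σ(ind U_i + 1). To see this, join the maps using an invariant partition of unity.

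**(I3)** A closed invariant subset of index at most d has an invariant open neighbourhood of index at most d. This follows from Tietze's theorem and averaging, because E_dG is an equivariant neighbourhood retract in a representation.

In Sections 3–6, fix a prime p and integers s ≥ 2, k ≥ 0 and n ≥ 1. Put

$$q=p^s,\qquad h=p^{s-1},\qquad N_j=2^{j+1}-1,\qquad \delta=\prod_{j=0}^k N_j!\,q^{N_j}.$$

Write ν_p for the p-adic valuation. Let Γ be the group of p-th roots of unity, acting on complex vector spaces by scalars. Indices in Sections 3–6 refer to Γ.

By (I1), a Γ-space has index at most 2i−1 if and only if it maps equivariantly to the sphere S^{2i−1} ⊂ ℂ^i.

## 3. The tower of links

Let θ be a Hermitian complex line. Let V(θ,N,c) be the space of polynomial maps θ → ℂ^c of degree at most N. Give it the L² norm for the uniform probability measure on the unit circle of θ.

Call f ∈ V(θ,N,c) a **link** if |f(t)| = 1 whenever |t| = 1. A link is thus a closed walk in S^{2c−1}, and rotating the parameter circle shunts it along itself.

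Write f = f₀ + … + f_N, with f_i homogeneous of degree i. For 1 ≤ r ≤ N and |t| = 1, set

$$a_r(f)(t)=\sum_{i=0}^{N-r}\langle f_{i+r}(t),f_i(t)\rangle ,$$

where the inner product is linear in its first argument. For |u| = 1 we have a_r(f)(ut) = u^r a_r(f)(t). So a_r(f) is naturally an element of the line $(\theta^*)^{\otimes r}$. Also a_r(uf) = a_r(f). On the unit circle,

$$|f(t)|^2=\|f\|^2+2\operatorname{Re}\sum_{r=1}^N a_r(f)(t).$$

Therefore

$$\text{a unit vector } f \text{ is a link}\iff a_1(f)=\dots=a_N(f)=0. \tag{1}$$

These definitions apply fibrewise to a Hermitian line bundle θ. They give the Hermitian vector bundle $V(\theta,N,c)=\bigoplus_{i=0}^N(\theta^*)^{\otimes i}\otimes\mathbb C^c$.

We define closed complex manifolds B₀, …, B_k recursively. Each is a projective bundle of lines, with a tautological Hermitian line bundle τ_j. Put $\theta_j=\tau_j^{\otimes q}$ and

$$B_0=\mathbb{CP}^1,\qquad B_{j+1}=\mathbb P\big(V(\theta_j,N_j,2)\big)\quad(0\le j<k).$$

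Since 2(N_j+1) = N_{j+1}+1, the fibre of B_{j+1} → B_j is a projective space of dimension N_{j+1}. Hence B = B_k has complex dimension b = N₀ + … + N_k.

Finally, let V = V(θ_k,N_k,n). This is a bundle over B of rank

$$m=n\,2^{k+1}.$$

A point of its unit sphere bundle S(V) is a tuple x = (ℓ₀, …, ℓ_k, f), where:

- ℓ₀ is a line in ℂ²;
- ℓ_{j+1} is a line in $V(\ell_j^{\otimes q},N_j,2)$, for 0 ≤ j < k;
- f is a unit vector in $V(\ell_k^{\otimes q},N_k,n)$.

The group Γ acts freely on S(V) by multiplying f and fixing the lines.

**Definition.** Let X₀ ⊂ S(V) consist of the tuples in which f is a link and the unit vectors of ℓ₁, …, ℓ_k are links.

By (1), the compact set X₀ is the zero set of a continuous Γ-invariant section σ of the pullback to S(V) of

$$F=\bigoplus_{j=0}^k\ \bigoplus_{r=1}^{N_j}(\theta_j^*)^{\otimes r}.$$

Here F is a bundle of rank b over B, with trivial Γ-action.

Let $\xi_j=c_1(\tau_j^*)$. Integrating over the fibres of the tower, starting at the top, gives $\int_B\xi_0^{N_0}\cdots\xi_k^{N_k}=1$. Therefore

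$$\int_B c_b(F)=\int_B\prod_{j=0}^k\prod_{r=1}^{N_j}(rq\,\xi_j)=\delta. \tag{2}$$

## 4. The tower has large index

**Proposition 5.** ind X₀ ≥ 2(m − (p−1)ν_p(δ) − 1).

We use two classical theorems. Write $\lambda_{-1}(E)=\sum_j(-1)^j[\Lambda^jE]$.

- **Thom isomorphism** [16]. For a complex Γ-vector bundle E over a compact space B, the kernel of K_Γ(B) → K_Γ(S(E)) is the ideal generated by λ₋₁(E).
- **Integrality** [1]. For a closed complex manifold B and α ∈ K(B), the number ∫_B ch(α) td(B) is an integer.

*Proof.* Suppose that g: X₀ → S^{2i−1} is equivariant. We show that

$$i\ge m-(p-1)\nu_p(\delta). \tag{3}$$

By Tietze's theorem and averaging, extend g to an equivariant map S(V) → ℂ^i. Let L be the standard one-dimensional representation of Γ. Then (σ,g) is a nowhere-zero equivariant section of $F\oplus L^{\oplus i}$ over S(V). This bundle therefore has a trivial line summand, so λ₋₁(F)(1−L)^i vanishes in K_Γ(S(V)).

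The action on B is trivial, so K_Γ(B) = K(B) ⊗ ℤ[L]/(L^p−1). With its scalar action, V is the equivariant bundle V⊗L. The Thom isomorphism gives an α ∈ K_Γ(B) with

$$\lambda_{-1}(F)\,(1-L)^i=\alpha\cdot\lambda_{-1}(V\otimes L).$$

Substitute a primitive p-th root of unity ω for L. Then α becomes an element α′ of K(B) ⊗ ℤ[ω]. Apply the Chern character, extended linearly with values in H\*(B;ℂ).

If x₁, …, x_b are the Chern roots of F, then

$$\operatorname{ch}\lambda_{-1}(F)=\prod_{j=1}^b(1-e^{x_j})=(-1)^b c_b(F),$$

because B has complex dimension b. The image of λ₋₁(V⊗L) is (1−ω)^m plus terms of positive degree, so it is invertible. As c_b(F) has top degree, we obtain

$$\operatorname{ch}\alpha'=(-1)^b(1-\omega)^{i-m}c_b(F).$$

Integrality and (2) now give δ(1−ω)^{i−m} ∈ ℤ[ω].

The norm of 1−ω from ℚ(ω) to ℚ is p. Taking norms shows that δ^{p−1}p^{i−m} is an integer, which is (3).

We may take i = ⌊(ind X₀)/2⌋ + 1, and the proposition follows. ∎

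## 5. The second factor

Consider the space of h-element subsets A ⊂ ℂ. It carries a real vector bundle W of rank h−1, whose fibre at A consists of the functions A → ℝ with sum zero. Let 𝒪 denote the coefficients 𝔽_p twisted by the orientation of W.

We use the following result, which goes back to Fuks [8] and Vassiliev [20].

**Fact** (Blagojević and Ziegler [2, §§3–4]). If h > 1 is a power of p, this configuration space contains a compact polyhedron C on which the Euler class e(W) ∈ H^{h−1}(C;𝒪) is nonzero.

In [2] the Euler class appears as the primary obstruction to a section of the sphere bundle of W. Their complex has dimension h−1 and a single orbit of top cells. The obstruction cocycle takes the value 1 there, whereas coboundaries take integer combinations of the numbers $\binom hj$ with 0 < j < h. All these numbers are divisible by p.

Identify S^{2h−1} with the set of complex polynomials Q of degree less than h whose coefficient vector has norm 1.

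**Definition.** Let

$$Y_0=\{(A,Q)\in C\times S^{2h-1}:\ |Q|\text{ is constant on }A\}.$$

The group Γ acts freely on this compact set by multiplying Q.

**Proposition 6.** ind Y₀ ≥ 2h−1.

*Proof.* Let Λ = S^{2h−1}/Γ be the lens space. A generator of H^{2h−1}(BΓ;𝔽_p) pulls back to a nonzero class β on Λ. By the Künneth formula, e(W) ⌣ β is nonzero on C×Λ.

Suppose that ind Y₀ ≤ 2h−2. By (I3), some invariant open neighbourhood U of Y₀ in C×S^{2h−1} maps equivariantly to E_{2h−2}Γ. Up to homotopy, the classifying map U/Γ → BΓ then factors through a complex of dimension 2h−2. So β vanishes on U/Γ.

Restricting |Q|² to A and subtracting its mean defines a section of W over C×Λ. Its zero set is Y₀/Γ. So e(W) vanishes on the complement of Y₀/Γ.

These two open sets cover C×Λ. Hence e(W) ⌣ β = 0, a contradiction. ∎

To each y = (A,Q) ∈ Y₀ we attach three homogeneous polynomials on ℂ²:

$$P_y(z,w)=\prod_{a\in A}(z-aw),\qquad Q_y(z,w)=w^hQ(z/w),\qquad R_y=P_y^{\,p}-Q_y^{\,p}.$$

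Their degrees are h, h and q, and they depend continuously on y. For γ ∈ Γ,

$$P_{\gamma y}=P_y,\qquad Q_{\gamma y}=\gamma Q_y,\qquad R_{\gamma y}=R_y. \tag{4}$$

Moreover,

$$P_y\text{ and }Q_y\text{ have no common zero in }\mathbb C^2\setminus\{0\}. \tag{5}$$

Indeed, P_y(z,0) = z^h, so a common zero would give a root of Q in A. As |Q| is constant on A, the polynomial Q would then have h roots. This is impossible, since Q is nonzero and has degree less than h.

## 6. The product has small index

**Proposition 7.** ind(X₀×Y₀) ≤ 2n+k. The same bound holds for each twisted action γ·(x,y) = (γx, γ^a y) with a coprime to p.

*Proof.* Let x = (ℓ₀, …, ℓ_k, f) ∈ X₀ and y ∈ Y₀. We try to construct linear isometric embeddings φ_j: ℓ_j → ℂ² and unit vectors $t_j\in\ell_j^{\otimes q}$, for j = 0, …, k. The vectors t_j are the marks.

Let φ₀ be the inclusion of ℓ₀. It is defined on all of D₀ = X₀×Y₀.

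Suppose that φ_j has been defined continuously on an open set D_j. Let D_{j+1} ⊂ D_j be the open set on which R_y∘φ_j is not identically zero on ℓ_j.

On D_{j+1}, there is a unit vector v ∈ ℓ_j for which R_y(φ_j v) is real and positive. Since R_y is homogeneous of degree q, this v is unique up to a q-th root of unity. Hence

$$t_j=v^{\otimes q}$$

is well defined and continuous on D_{j+1}. If j < k, define

$$\varphi_{j+1}(g)=g(t_j)\qquad(g\in\ell_{j+1}).$$

This map is linear. It is isometric because the unit vectors of ℓ_{j+1} are links. This completes the recursion.

The construction uses only ℓ₀, …, ℓ_k and R_y. By (4), all the D_j, φ_j and t_j are unchanged when Γ acts on either factor.

*Where all marks exist.* On D_{k+1}, consider the map

$$(x,y)\longmapsto f(t_k).$$

It takes values in S^{2n−1} because f is a link. It is equivariant for each action under consideration. Thus ind D_{k+1} ≤ 2n−1.

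*Where a mark fails.* For 0 ≤ j ≤ k, let U_j ⊂ D_j be the set on which

$$|R_y(\varphi_jv)|<|P_y(\varphi_jv)|^p$$

for one, and hence every, nonzero v ∈ ℓ_j. This set is open and invariant.

If R_y(φ_j v) = 0, then (5) and the injectivity of φ_j give P_y(φ_j v) ≠ 0. So U_j contains D_j ∖ D_{j+1}.

On U_j, the ratio

$$\rho=\frac{Q_y(\varphi_jv)}{P_y(\varphi_jv)}$$

is independent of v and satisfies |1−ρ^p| < 1. In particular, ρ^p has positive real part. So there is a unique κ ∈ Γ whose angular distance from ρ is less than π/(2p).

The function κ: U_j → Γ is locally constant. By (4), it satisfies κ(γx, γ^a y) = γ^a κ(x,y). If aa′ ≡ 1 (mod p), then κ^{a′} is an equivariant map U_j → Γ. Thus U_j has index at most 0.

The sets U₀, …, U_k and D_{k+1} cover X₀×Y₀. By (I2), its index is at most (k+1) + 2n − 1 = 2n+k. ∎

**Passing to finite complexes.** The spaces S(V) and C×S^{2h−1} have arbitrarily fine equivariant triangulations, obtained by triangulating their quotients. By (I3), for each of the p−1 twisted actions, X₀×Y₀ has an invariant neighbourhood of index at most 2n+k in the product of these spaces.

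Let X and Y be the unions of the closed simplices meeting X₀ and Y₀, respectively. By compactness, if the triangulations are fine enough, X×Y lies in all these neighbourhoods. Enlarging a space cannot decrease its index. So X and Y are finite free Γ-complexes with

$$
\begin{aligned}
\operatorname{ind}X&\ge 2\big(n2^{k+1}-(p-1)\nu_p(\delta)-1\big),\\
\operatorname{ind}Y&\ge 2p^{s-1}-1,\\
\operatorname{ind}(X\times Y)&\le 2n+k\quad\text{for every twisted action.}
\end{aligned}
\tag{6}
$$

## 7. Proofs of the main results

### Proof of Theorem 1

Take p = 2, k = 0, n = ⌊d/2⌋ ≥ 6 and s = n−2. Then δ = 2^s, and (6) gives

$$\operatorname{ind}X\ge2(2n-s-1)=2n+2>d,$$

$$\operatorname{ind}Y\ge2^{n-2}-1\ge 2n+2>d,$$

$$\operatorname{ind}(X\times Y)\le2n\le d .$$

For d = 12, these bounds are ind X ≥ 14, ind Y ≥ 15 and ind(X×Y) ≤ 12. ∎

### Proof of Theorem 2

*Step 1: the group Γ.* Take

$$s=\lceil\log_2(M+1)\rceil,\qquad k=s-2,\qquad n=2(p-1)s+3.$$

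Legendre's formula gives ν_p(N!) ≤ N/(p−1). Also N₀ + … + N_k < 2^{k+2}. Hence

$$(p-1)\nu_p(\delta)\le\big((p-1)s+1\big)\sum_{j=0}^kN_j<(n-1)2^{k+1}.$$

By (6), we have ind X ≥ 2^{k+2} = 2^s > M and ind Y ≥ 2^s − 1 ≥ M. Under every twisted action, the product has index at most

$$T:=2n+k=(4p-3)s+4.$$

*Step 2: the group G.* Identify Γ with a subgroup of G. As in [6], we use induced spaces.

For any Γ-space Z, the G-maps from G×_Γ Z to E_dG correspond to the Γ-maps from Z to E_dG. By (I1), there are Γ-maps in both directions between E_dG and E_dΓ. So

$$\operatorname{ind}_G(G\times_\Gamma Z)=\operatorname{ind}_\Gamma Z .$$

In particular, X′ = G×_Γ X and Y′ = G×_Γ Y have index at least M.

We have X′×Y′ ≅ G×_Γ (X×Y′), so it remains to bound the Γ-index of X×Y′. This space is the disjoint union of the pieces X×gY, one for each coset gΓ. The group Γ permutes the pieces in orbits of size p or 1.

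The union of an orbit of size p has index 0. A piece X×gY is invariant exactly when g normalises Γ. It is then a copy of X×Y with the twisted action

$$\gamma\cdot(x,y)=\big(\gamma x,(g^{-1}\gamma g)y\big),$$

so it has index at most T. Therefore ind_G(X′×Y′) ≤ T.

*Step 3: index exactly M.* Passing from one skeleton of a free complex to the next raises the index by at most 1. This follows from (I2) and (I3), since the union of the new open simplices has index 0. So X′ and Y′ have skeleta of index exactly M. The product of these skeleta has index at most T. ∎

### Proof of Corollary 3

Take X and Y from Theorem 2, and use the following cover from [6, 7]. Let t ∈ [0,1] be the join coordinate. The open set {t ≠ 1/2} maps equivariantly to X ⊔ Y, and the open set {0 < t < 1} maps equivariantly to X×Y. By (I2),

$$\operatorname{ind}(X*Y)\le M+\operatorname{ind}(X\times Y)+1=M+O(\log M).\qquad∎$$

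### Proof of Corollary 4

Recall that Hom(K₂,H) is the order complex of the poset of pairs of nonempty vertex sets that are completely joined in H. The involution swaps the two sets.

For a finite free ℤ/2-complex Z with involution ι, we use Csorba's graph H(Z) from [5]. Its vertices are those of Z, and u ∼ v when {u, ιv} is a vertex or an edge of Z. Freeness excludes loops. Sending a simplex Δ to (Δ, ιΔ) is an equivariant map of posets. Hence ind Hom(K₂,H(Z)) ≥ ind Z.

By Theorem 2, there are X and Y of index M and an equivariant map g: X×Y → S^d, where d = 5⌈log₂(M+1)⌉ + 4.

Cover S^d by the radial projections of the d+2 facets of an inscribed regular simplex. These closed sets contain no antipodal pairs. So for some ε > 0, none of them contains points z and z′ with |z+z′| < ε.

By uniform continuity, we can subdivide X and Y so finely that |g(x,y) + g(x′,y′)| < ε whenever (x,y) and (x′,y′) are adjacent in H(X)×H(Y). Colour each vertex (x,y) by a set of the cover containing g(x,y). This is a proper colouring with d+2 colours. ∎

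## 8. What remains open

We do not decide whether S^d is multiplicative for 2 ≤ d ≤ 11. We also do not decide whether T_{ℤ/2}(M) tends to infinity [6, Question 1]. Theorem 2 shows that its growth is at most logarithmic.

Two further ingredients have classical precedents. Polynomial loops are a standard finite-dimensional model for loop spaces [12]. The use of the Euler class of W to equalise a function over a configuration comes from work on convex equipartitions [2, 11]. The original graph conjecture is in [9].
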